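# Supports, annihilators and Bernstein's inequality for quantized symplectic singularities and Cherednik algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a finitely generated module over a filtered quantization of a conical symplectic singularity, a symplectic reflection algebra, or the Cherednik algebra of a smooth affine variety. We prove that the associated variety of the annihilator of $M$ is the smallest closed union of symplectic leaves containing the singular support of $M$. This gives the generalized Bernstein inequality for all these algebras and all parameters. For symplectic reflection algebras and Cherednik algebras we also prove that holonomic modules have finite length. We deduce that push-forward and pull-back preserve holonomic Cherednik modules with no condition on the parameter $c$.

## 1. Introduction

We work over $\mathbb C$ and consider three families of filtered algebras $\mathcal A$.

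* **(I)** Filtered quantizations of conical symplectic singularities.
* **(II)** Symplectic reflection algebras $H_{1,c}$. These include rational Cherednik algebras with the Bernstein filtration.
* **(III)** The Cherednik algebras $H_{c,\omega}(W,U)$ of [Et], with the order filtration. Here $U$ is smooth and affine, and the finite group $W$ need not act faithfully.

In each case $\operatorname{gr}\mathcal A$ is finite over a central Poisson subalgebra $C$, and $X=\operatorname{Spec}C$ has finitely many symplectic leaves. A finitely generated module $M$ has a singular support $V(M)\subset X$. It is *holonomic* if $V(M)$ meets every leaf in an isotropic subvariety. The *generalized Bernstein inequality* is the statement
$$2\dim V(M)\ \ge\ \dim V(\mathcal A/\operatorname{Ann}M).\tag{B}$$

### Previous results

Inequality (B) is due to Bernstein for Weyl algebras, and to Gabber and Joseph for enveloping algebras of algebraic Lie algebras. Etingof and Ginzburg conjectured it for family (II); see [L3, §1].

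Losev [L2] stated (B) for simple modules when the leaves have finite algebraic fundamental groups. Assuming also that the regular bimodule has finite length, he deduced (B) for all modules, and finite length for holonomic ones. The proof of the Etingof–Ginzburg conjecture in [L3] quotes these results. So does Thompson's paper [Th], which shows that push-forward along affine open embeddings preserves holonomicity for generic $c$.

Losev has since announced a gap in the proof of [L2, Theorem 1.1]. I follow the account in the introduction of Bellamy, Etingof and Thompson [BET]. The current version of [BET] proves finite length, and an extension property for holonomic Cherednik modules, only under a genericity condition. Roughly, $c$ must be spherical on the factors $G(m,p,n)$ of the local reflection groups and regular on all other factors. The authors expect both statements to hold for all $c$, and their main theorems are conditional on them.

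For simple modules in category $\mathcal O$ of a symplectic resolution, the support formula below is [BLPW, Theorem 6.8].

### New results

**Theorem A.** *Let $\mathcal A$ belong to (I), (II) or (III), and let $M\neq0$ be finitely generated. Then $V(\mathcal A/\operatorname{Ann}M)$ is the union of the closures of the leaves that meet $V(M)$. Inequality (B) holds, and it is an equality if $M$ is holonomic.*

**Theorem B.** *Let $\mathcal A$ belong to (II) or (III), or let it belong to (I) and satisfy the descending chain condition on two-sided ideals.*

1. *For every closed union of leaves $Y$ there is an ideal $I_Y$ such that a finitely generated module $M$ has $V(M)\subset Y$ if and only if $I_YM=0$.*
2. *If $M$ is simple, then $V(\mathcal A/\operatorname{Ann}M)$ is the closure of one leaf, and every irreducible component of $V(M)$ meets that leaf.*
3. *Holonomic modules have finite length.*

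The chain condition holds for quantized symplectic resolutions by [L2, Theorem 1.3].

**Theorem C.** *Let $c,\omega$ be arbitrary, let $f\in\mathbb C[U]^W$, and put $H=H_{c,\omega}(W,U)$.*

1. *Every simple holonomic $H[f^{-1}]$-module is the localization of a simple holonomic $H$-module.*
2. *Every holonomic $H[f^{-1}]$-module is finitely generated and holonomic over $H$.*

Theorems B(3) and C(1) are the two statements assumed in [BET]. The main results of that paper therefore hold over $\mathbb C$ for every $c$ (with $\omega$ Zariski locally trivial, as in its introduction):

* push-forward and pull-back along melys morphisms preserve holonomicity;
* simple holonomic modules are classified by admissible data;
* Ext groups between holonomic modules are finite-dimensional.

Theorems 1.1 and 1.2 of [L2] are not used here, and our results go beyond them in two ways. In family (I), Theorem A needs no finite length hypothesis. In family (III), the leaves may have infinite fundamental groups. I do not prove the chain condition, or finite length, for all of family (I).

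### Method

Near a general point of $V(M)$, the algebra is a product of a Weyl algebra and a slice algebra $\mathcal B$. The problem is to show that $\mathcal B$ acts through a finite-dimensional quotient.

A trace argument shows that $\mathcal B$ acts through a pro-finite-dimensional quotient (§3). This suffices for (II) and (III). For (I), an infinite-dimensional image would produce a function of negative degree on a component of $V(M)$, constant along its characteristic foliation. We show that no such function exists (§6).

The use of slices, and the idea of recovering ideals from completions, come from Losev [L1, L2]. The use of traces modulo a power of $\hbar$ goes back to Gabber [Ga].

## 2. Slices

Let $\mathcal A_\hbar$ be the Rees algebra, and let $-d$ be the degree of the Poisson bracket. Write $\{a,b\}=\hbar^{-d}[a,b]$. Every $c\in C$ has a lift $\tilde c\in\mathcal A_\hbar$ such that $\{\tilde c,\cdot\}$ preserves $\mathcal A_\hbar$. We write $H_c$ for the Hamiltonian vector field of a function $c\in C$, and $\mathsf{eu}$ for the Euler derivation of $\mathcal A_\hbar$. Multiplying all degrees by an integer adjoins a root of $\hbar$ and changes no supports.

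For an ideal $I$, let $I_\hbar$ be its Rees ideal. The variety $V(\mathcal A/I)$ is a union of leaves, and
$$V(\mathcal A/II')=V(\mathcal A/I)\cup V(\mathcal A/I').$$
The *generic leaf* of an irreducible closed set $Z\subset X$ is the leaf containing a dense open subset of $Z$. Whenever a leaf $\mathcal L$ is fixed, $2m$ is its dimension and $\mathfrak p\subset C$ is its ideal.

For $x\in X$, let $\mathfrak M_x\subset\mathcal A_\hbar$ be generated by $\hbar$ and the lifts of functions vanishing at $x$. The $\mathfrak M_x$-adic completion $\hat{\mathcal A}_x$ is Noetherian and flat over $\mathcal A_\hbar$, and completion is exact on finitely generated modules [ES, Appendix]. Given a good filtration on $M$, we write $M_\hbar$ for its Rees module and $\hat M_x$ for the completion.

**Lemma 2.1.** *Let $x,y\in\mathcal L$, and let $P\subset\mathcal A$ be an ideal. There is a $\mathbb C[[\hbar]]$-algebra isomorphism $\hat{\mathcal A}_x\cong\hat{\mathcal A}_y$ matching the completions of $P_\hbar$ and, modulo $\hbar$, those of $C$ and $\mathfrak p$.*

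*Proof.* Divide $\mathcal O_{\mathcal L}\otimes\mathcal A_\hbar$ by the $n$-th power of the ideal generated by $\hbar$ and all $c\otimes1-1\otimes\tilde c$. This gives a coherent sheaf of algebras with fibres $\mathcal A_\hbar/\mathfrak M_x^n$. The derivations $H_c\otimes1+1\otimes\{\tilde c,\cdot\}$ act on it and preserve all the listed data.

The $H_c$ span the tangent spaces of $\mathcal L$. So the sheaf is locally free, and parallel transport identifies the fibres together with these data. The isomorphisms at level $n$ form a torsor under an algebraic group. These torsors satisfy the Mittag-Leffler condition, so their inverse limit is nonempty. ∎

Let $\mathbb A$ be the formal Weyl algebra over $\mathbb C[[\hbar]]$ on $q_1,p_1,\dots,q_m,p_m$, with $[p_i,q_j]=\delta_{ij}\hbar^d$. Put $R=\mathbb A/\hbar\mathbb A$.

**Proposition 2.2.** *After rescaling degrees, each leaf $\mathcal L$ has a filtered algebra $\mathcal B$, with the same $d$, such that for all $x\in\mathcal L$*
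$$\hat{\mathcal A}_x\cong\mathbb A\,\hat\otimes_{\mathbb C[[\hbar]]}\,\hat{\mathcal B}_0.\tag{2.1}$$
*Here $S=\operatorname{Spec}C_{\mathcal B}$ is a cone with vertex $0$. Modulo $\hbar$, (2.1) identifies the formal germ $\hat X_x$ with $\operatorname{Spf}R\times\hat S_0$, and the germ of $\mathcal L$ with $\operatorname{Spf}R\times\{0\}$.*

*In families (II) and (III), $\mathcal B$ is a matrix algebra over a symplectic reflection algebra, possibly of a non-faithful action. In family (I), $\mathcal B$ belongs to (I), and every continuous $\mathbb C[[\hbar]]$-linear derivation of $\hat{\mathcal A}_x$ has the form $\{f,\cdot\}$.*

*Proof.* This assembles known results. For (II) it is [L1, Theorem 1.2.1].

For (III), double the order filtration and write $x=(u,\xi)$. Along the orbit of $u$, the algebra is formally a matrix algebra over the rational Cherednik algebra of $(W_u,T_uU)$, compatibly with filtrations; see [Et] and [BE, Theorem 3.2]. As an ungraded algebra, the Rees algebra of the latter is also the Rees algebra of its Bernstein filtration. Now apply [BE, Theorem 3.2] at $\xi$, with vectors and covectors exchanged. Its explicit formulas do not use faithfulness.

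For (I), we use Kaledin's conjecture, proved in [XZ]: every formal germ of a symplectic singularity is that of a conical one. Splitting off homogeneous Darboux coordinates gives $S$. The rest is in [L3, §2.4], and we recall the argument.

Poisson derivations of these formal germs are Hamiltonian. This gives the last assertion by successive approximation in $\hbar$. The quantum Darboux theorem gives $\hat{\mathcal A}_x=\mathbb A\hat\otimes\underline{\mathcal A}$. After subtracting some $\{f,\cdot\}$, the derivation $\mathsf{eu}$ preserves $\underline{\mathcal A}$ and lifts the Euler field of $S$. The eigenspaces of its semisimple part span the required Rees algebra $\mathcal B_\hbar$.

By Lemma 2.1, one $\mathcal B$ serves the whole leaf. ∎

Let $J\subset\mathcal B$ be the intersection of the annihilators of the finite-dimensional simple modules. It has finite codimension, by [ES] in family (I) and by Lemma 2.3 below otherwise. We shall use the following fact.

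> **(2.2)** $J^r$ acts by zero in every $r$-dimensional representation of $\mathcal B$ over any extension field of $\mathbb C$.

Indeed, this holds at all closed points of the representation scheme, which has finite type.

We say that **(R)** holds if there is an $n$ with $J^n=J^{n+1}$ for every leaf.

**Lemma 2.3.** *The finite-dimensional cyclic modules of a symplectic reflection algebra have bounded dimension. Hence (R) holds in families (II) and (III).*

The existence of a smallest ideal of finite codimension is obtained differently in [L3]. The trace relation in the following short proof is standard.

*Proof.* Let $\Gamma$ act on the symplectic space $\mathfrak v$. The relations are
$$[u,v]=\omega(u,v)+\sum_s c(s)\,\omega_s(u,v)\,s.$$
Let $\chi$ be the $\Gamma$-character of a finite-dimensional cyclic module $N$.

If $\mathfrak v^g\ne0$, choose $u,v\in\mathfrak v^g$ with $\omega(u,v)=1$. The element $g[u,v]=[u,gv]$ has trace zero, so
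$$\chi(g)=-\sum_s c(s)\,\omega_s(u,v)\,\chi(gs).$$
If $\omega_s(u,v)\neq0$, then $\operatorname{im}(s-1)\cap(\mathfrak v^g)^\perp=0$. Hence $\mathfrak v^{gs}=\mathfrak v^g\cap\mathfrak v^s$, which is smaller than $\mathfrak v^g$. By induction, $\dim N=\chi(1)$ is a fixed linear combination of the values $\chi(g)$ with $\mathfrak v^g=0$.

Fix such a $g$, with eigenvalues $\zeta_1,\dots,\zeta_k\ne1$ on $\mathfrak v$. The module $\operatorname{gr}N$ is a quotient of $S\mathfrak v\otimes\mathbb C\Gamma$. Choose $g$-eigenbases of $\mathfrak v$ and $\mathbb C\Gamma$, and a term order. The standard monomials form an eigenbasis of $\operatorname{gr}N$. Their exponents form $|\Gamma|$ finite downward closed sets $O\subset\mathbb N^k$.

Fix an integer $T\geq1$. At most $T^k$ points of $O$ have all coordinates below $T$. The points whose first coordinate of size at least $T$ is the $i$-th form at most $|O|/T$ segments in direction $i$. On each segment the sum of the eigenvalues has absolute value at most $2/|1-\zeta_i|$. Therefore
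$$\dim N\le\kappa\,(T^k+\dim N/T),$$
with $\kappa$ independent of $N$ and $T$. Taking $T\ge2\kappa$ bounds $\dim N$. So there is a smallest ideal of finite codimension, and (R) follows. ∎

## 3. Slopes at a generic point

### Generic modules and lattices

Let $\mathcal R$ be either $\mathbb A$, or $\mathcal A_\hbar$ with $\mathcal A$ in family (I). In both cases $\mathcal R/\hbar^d$ is commutative. Let $E$ be a finitely generated $\mathcal R$-module without $\hbar$-torsion. Let $\mathfrak q$ be a minimal prime of the support of $E/\hbar E$.

The elements whose reductions lie outside $\mathfrak q$ form an Ore set in each $\mathcal R/\hbar^n$. Localizing and passing to the limit gives a Noetherian ring $\mathcal R_{\mathfrak q}$ and a module $L_0$. This construction is exact. The module $L_0$ is $\hbar$-complete and $\hbar$-torsion-free, and $L_0/\hbar L_0=(E/\hbar E)_{\mathfrak q}$ has finite length $r$. We call $N=L_0[\hbar^{-1}]$ the *generic module*. It has length at most $r$ over $\mathcal R_{\mathfrak q}[\hbar^{-1}]$.

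We adjoin a root $t=\hbar^{1/l}$ and enlarge $l$ when necessary. A *lattice* is an $\mathcal R_{\mathfrak q}[t]$-module $L$ lying between $\hbar^aL_0[t]$ and $\hbar^{-a}L_0[t]$ for some $a$. A set is *bounded* if it lies in a lattice. Comparing indices shows that $L/tL$ has length $r$ for every lattice.

Fix a coefficient field $K\supset\mathbb C$ in the completion of the local ring $\mathcal R_{\mathfrak q}/\hbar^d$. Then $L/\hbar^dL$ is free of rank $r$ over $K[t]/(\hbar^d)$. Each element of $K$ acts on it as some element of $\mathcal R_{\mathfrak q}$ does.

Let $\mathcal S\subset\operatorname{End}_{\mathbb C[\hbar]}N$ be an $\mathcal R_{\mathfrak q}$-sub-bimodule. Call it *admissible* if $\mathcal SL_0$ is bounded and $[\mathcal R_{\mathfrak q},\mathcal S]\subset\hbar^d\mathcal S$. If an admissible $\mathcal S$ preserves $L$, it acts $K[t]$-linearly on $L/\hbar^dL$. Its elements then have traces in $K[t]/(\hbar^d)$.

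**Lemma 3.1.** *Let $\mathcal S$ be admissible and not nilpotent. There are $\alpha\in\mathbb Q$ and a lattice $L$ such that $\hbar^{-\alpha}\mathcal S$ preserves $L$ and is not nilpotent on $L/tL$.*

Equivalently, the modules $\hbar^{-j\alpha}\mathcal S^jL_0$ are uniformly bounded and do not tend to zero. So $\alpha$ is unique, and non-nilpotence holds on every stable lattice. We call $\alpha$ the *slope* of $\mathcal S$.

*Proof.* Call $\beta\in\mathbb Q$ *allowed* if $\mathcal SL\subset\hbar^\beta L$ for some lattice $L$. Allowed numbers exist.

They are also bounded above. The chain $\mathcal S^jN$ stabilizes at some $N'=\mathcal SN'\neq0$. The module $L'=L_0\cap N'$ is finitely generated, so $\hbar^aL'\subset\mathcal SL'$ for some $a$. Iterating gives $\hbar^{aj}L'\subset\mathcal S^jL_0$, which forces $\beta\le a$.

By the Nagata–Higman theorem and the polarized Cayley–Hamilton identity, there is an $n=n(r)$ with the following property. Over a commutative $\mathbb Q$-algebra, a product of $n$ matrices of size $r$ is a universal multilinear combination of shorter products, with products of traces as coefficients.

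Put $\varepsilon=d/2n$. We show that, starting from an allowed $\beta$, either we find $\alpha$, or $\beta+\varepsilon$ is allowed. This proves the lemma.

Rescale $\mathcal S$ so that $\beta=0$. Let $v$ denote $\hbar$-adic order, with $v(0)=\infty$, and put
$$\gamma=\min\Big(\{\varepsilon\}\cup\{v(\operatorname{tr}_Lu)/j:\ u\in\mathcal S^j,\ 1\le j\le n\}\Big).$$
The matrix identity gives
$$\mathcal S^nL\subset\sum_{j<n}\hbar^{(n-j)\gamma}\mathcal S^jL+\hbar^dL.$$
Hence $L''=\sum_{j<n}\hbar^{-j\gamma}\mathcal S^jL$ is stable under $\hbar^{-\gamma}\mathcal S$, so $\gamma$ is allowed. If $\gamma=\varepsilon$, we are done.

Otherwise choose $u\in\mathcal S^j$ with $v(\operatorname{tr}_Lu)=j\gamma$ and $j\le n$. The inclusion $L\to L''$ and the map $\hbar^{n\gamma}:L''\to L$ commute with $u$. By cyclicity of the trace,
$$\hbar^{n\gamma}\operatorname{tr}_Lu=\hbar^{n\gamma}\operatorname{tr}_{L''}u\quad\text{in }K[t]/(\hbar^d).$$
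Since $(n+j)\gamma<d$, the operator $\hbar^{-j\gamma}u$ has nonzero trace on $L''/tL''$. So $\alpha=\gamma$. ∎

### The slice algebra acts boundedly

Let $\mathcal A$ be in any of the three families. Let $Z$ be an irreducible component of $V(M)$, with generic leaf $\mathcal L$. Choose a smooth point $x$ of $V(M)$ in $Z\cap\mathcal L$.

A power of $\mathfrak p$ kills $\hat M_x/\hbar$. So $\hat M_x$ is finitely generated over $\mathbb A$, with support the germ of $Z$. Gabber's involutivity theorem [Ga] gives:

> **(3.1)** $Z\cap\mathcal L$ is coisotropic in $\mathcal L$.

Let $\hat N$ be the generic module of the $\mathbb A$-module $\hat M_x$. The algebra $\mathcal B\subset\mathcal B_\hbar[\hbar^{-1}]$ acts on it and commutes with $\mathbb A_{\mathfrak q}$.

**Proposition 3.2.** *The module $\hat N$ has a $\mathcal B$-stable lattice $L$, and $J^rL\subset tL$.*

*Proof.* The algebra $B=\operatorname{gr}\mathcal B$ is finite over a finitely generated commutative graded algebra. So for sufficiently divisible $e$ we have $(\mathcal B_{\le e})^j=\mathcal B_{\le je}$ for all $j\geq1$.

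The bimodule $\mathcal S=\mathbb A_{\mathfrak q}\mathcal B_{\le e}$ is admissible and contains $1$. Write its slope as $-\rho e$, so that $\rho\ge0$. The bimodule $\hbar^e\mathcal S$ preserves $L_0$. It is nilpotent modulo $\hbar$, because elements of $B$ of large degree kill $\hat M_x/\hbar$. Thus $\rho<1$.

By the definition of the slope,
$$L=\sum_{i\ge0}\hbar^{\rho i}\mathcal B_{\le i}L_0[t]$$
is a lattice. We claim that $\rho=0$.

Suppose $\rho>0$. The maps $b\mapsto\hbar^{\rho i}b$, for $b\in\mathcal B_{\le i}$, then define a $K$-linear action of $B$ on $L/tL$. In this action $B_e$ is not nilpotent. So $C_{\mathcal B}$ has a joint eigenvalue $z\in S(\bar K)$ other than the vertex.

Let $a,b\in\mathcal B$ lift homogeneous elements $\bar a,\bar b\in C_{\mathcal B}$ of degrees $i,j$. Then
$$[\hbar^{\rho i}a,\hbar^{\rho j}b]=\hbar^{\rho d}\cdot\hbar^{\rho(i+j-d)}[a,b].$$
The left side has trace zero on $L/\hbar^dL$. Since $\rho d<d$, it follows that $\{\bar a,\bar b\}$ has trace zero on $L/tL$.

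On $\bar K\otimes C_{\mathcal B}$ this trace is a sum of evaluations at finitely many points, with positive integer multiplicities. Choose functions with arbitrary first jets at $z$ and zero first jets at the other points. We find that the Poisson bivector vanishes at $z$. But its zero locus is finite and conical, so it contains only the vertex. This is a contradiction.

Thus $\rho=0$, and $L$ is $\mathcal B$-stable. The last assertion is (2.2) applied to $L/tL$. ∎

## 4. The ideal of a leaf

Fix $\mathcal L$. For $x\in\mathcal L$, put
$$\mathcal J_x=\hat{\mathcal A}_xJ_\hbar,\qquad Q_x=\hat{\mathcal A}_x/\mathcal J_x=\mathbb A\otimes_{\mathbb C[\hbar]}(\mathcal B/J)_\hbar.$$
The algebra $Q_x$ is free over $\mathbb A$, of rank $b=\dim\mathcal B/J$.

**Lemma 4.1.**

(a) *Consider the ideals of $\hat{\mathcal A}_x$ whose quotient has no $\hbar$-torsion and, modulo $\hbar$, is killed by a power of $\mathfrak p$. Then $\mathcal J_x$ is the smallest semiprime one.*

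(b) *Every ring derivation $\delta$ of $\hat{\mathcal A}_x$ with $\delta\hbar=0$ or $\delta\hbar=\hbar$ preserves $\mathcal J_x$. Here $\delta$ need not be $\mathbb C$-linear.*

*Proof.* (a) Such a quotient $Q$ is finite over $\mathbb A$. The ring $\mathbb A[\hbar^{-1}]$ is simple with centre $\mathbb C((\hbar))$. So its tensor product with its centralizer embeds in $Q[\hbar^{-1}]$, and the centralizer is finite-dimensional over $\mathbb C((\hbar))$. By (2.2), the image of $\mathcal J_x$ in $Q$ is nilpotent. Finally, $Q_x[\hbar^{-1}]$ is a product of simple rings, so $\mathcal J_x$ is semiprime.

(b) Write $\delta\hbar=\lambda\hbar$. The operators $\{p_i,\cdot\}$ and $\{q_i,\cdot\}$ are partial derivatives up to sign. Apply $\delta$ to the Weyl relations and use the formal Poincaré lemma. This gives an $f$ such that $\delta'=\delta-\{f,\cdot\}$ satisfies $\delta'q_i=0$ and $\delta'p_i=\lambda d\,p_i$. Hence $\delta'$ preserves the centralizer $E=\hat{\mathcal B}_0[\hbar^{-1}]$ of the $p_i,q_i$.

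Choose a standard polynomial identity satisfied by $\mathcal B/J$. Let $T\subset E$ be the ideal generated by its values. Then $\delta'T\subset T\subset JE$. Also $J^n\subset T$ for some $n$. Indeed, $\mathcal B/(\mathcal B\cap T)$ is an affine Noetherian PI algebra, so its simple modules are finite-dimensional and its Jacobson radical is nilpotent.

For $a_1,\dots,a_n\in JE$ we get
$$0\equiv\delta'^n(a_1\cdots a_n)\equiv n!\,\delta'a_1\cdots\delta'a_n\pmod{JE}.$$
So the image of $\delta'(JE)$ is a nilpotent ideal of the semisimple algebra $E/JE$, and is zero. Therefore $\delta$ preserves $\mathcal J_x[\hbar^{-1}]$, and hence $\mathcal J_x$. ∎

**Proposition 4.2.** *There is an ideal $P=P_{\mathcal L}\subset\mathcal A$ such that $V(\mathcal A/P)\subset\overline{\mathcal L}$ and $\hat{\mathcal A}_xP_\hbar=\mathcal J_x$ for every $x\in\mathcal L$.*

*Proof.* If $b=0$, take $P=\mathcal A$. Assume $b>0$.

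Choose a countable algebraically closed field $k\subset\mathbb C$ over which $\mathcal A_\hbar$, $C$ and $\mathcal L$ are defined. Choose $y\in\mathcal L$ generic over $k$. Let $\psi:\mathcal A_\hbar\to Q=Q_y$ be the natural map, and put $I_n=\psi^{-1}(\hbar^nQ)$.

The elements of $\operatorname{Der}(\mathbb C/k)$ and $\operatorname{Aut}(\mathbb C/k(y))$ act on the coefficients of $\mathcal A_\hbar$. They extend to $\hat{\mathcal A}_y$ and, by Lemma 4.1, descend to $Q$. So do $\mathsf{eu}$ and the $\{\tilde c,\cdot\}$. Thus $I_n$ is graded and stable under the $\{\tilde c,\cdot\}$. Being stable under $\operatorname{Der}(\mathbb C/k)$, it is defined over $k$.

The maps $\hbar^{-n}\psi$ identify the modules $F_n=I_n/I_{n+1}$ with an increasing chain of finitely generated $C$-submodules of $Q/\hbar Q$. The module $Q/\hbar Q$ has a filtration with $b$ factors isomorphic to $\hat{\mathcal O}_{\mathcal L,y}$. So $\mathfrak p$ is the only associated prime of $F_n$.

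*Step 1: $F_n$ has length at most $b$ at $\mathfrak p$.* Call an element *invariant* if it is killed by $\operatorname{Der}(\mathbb C/k)$ and fixed by $\operatorname{Aut}(\mathbb C/k(y))$. We first show that the invariants in $\Omega=\operatorname{Frac}\hat{\mathcal O}_{\mathcal L,y}$ are $k(\mathcal L)$.

Choose local coordinates $z_i\in k(\mathcal L)$. Their values at $y$ are algebraically independent over $k$. So there are $\delta_j\in\operatorname{Der}(\mathbb C/k)$ with $\delta_j(z_i-z_i(y))=-\delta_{ij}$. These derivations differentiate the lowest term of a power series. Hence they preserve no nonzero proper ideal of $\hat{\mathcal O}_{\mathcal L,y}$.

Let $g\in\Omega$ be invariant. Its ideal of denominators is preserved by the $\delta_j$, so $g$ is regular. Its value at $y$ lies in $k(y)$, so it equals $g_0(y)$ for some $g_0\in k(\mathcal L)$. Then $g-g_0$ generates a proper stable ideal, so $g=g_0$.

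The usual minimal relation argument now applies to any $\Omega$-vector space with compatible actions: invariant vectors independent over $k(\mathcal L)$ are independent over $\Omega$. Apply this to the $\mathfrak p$-adic graded pieces of the generic stalk of $Q/\hbar Q$, whose total dimension is $b$. The $k$-form of $F_n$ consists of invariants, so the bound follows.

*Step 2: the chain $F_n$ stabilizes.* The map $\hat C_y\otimes_CF_n\to Q/\hbar Q$ is surjective, already for $n=0$. Its source has a single associated prime, and has length at most $b$ there. Therefore
$$\hat C_y\otimes_CF_n\cong Q/\hbar Q.\tag{4.1}$$
So $F_n/F_0$ vanishes at $y$. Its support is stable under Hamiltonian vector fields, and hence lies in $\partial\mathcal L=\overline{\mathcal L}\setminus\mathcal L$.

Thus all $F_n$ lie in $\Gamma(X\setminus\partial\mathcal L,F_0)$. The boundary is empty or has codimension at least two in $\overline{\mathcal L}$, so this module is finitely generated [EGA, 5.11.1]. Hence $F_n=F_{n_0}$ for all $n\ge n_0$.

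*Step 3: the ideal.* Stabilization says that $I_n=\hbar^{n-n_0}I_{n_0}+I_{n+1}$. So in each degree the chain $I_n$ is eventually constant. The ideal $\ker\psi=\bigcap I_n$ is graded with $\hbar$-torsion-free quotient, so it equals $P_\hbar$ for an ideal $P$. We obtain
$$I_n\subset P_\hbar+\hbar^{n-n_0}\mathcal A_\hbar.\tag{4.2}$$
Modulo $\hbar$, the ideal $I_{n_0+1}\supset I_1^{n_0+1}$ contains a power of $\mathfrak p$. So $V(\mathcal A/P)\subset\overline{\mathcal L}$.

By (4.1), the completion of $\mathcal A_\hbar/I_n$ at $y$ is $Q/\hbar^nQ$. Hence $\mathcal J_y\subset\hat{\mathcal A}_yI_n$ for all $n$. With (4.2), this gives $\mathcal J_y=\hat{\mathcal A}_yP_\hbar$. Lemmas 2.1 and 4.1(a) transfer the equality to every $x\in\mathcal L$. ∎

## 5. Proof of Theorem B

Condition (R) holds in (II) and (III) by Lemma 2.3. Under the chain condition the powers of $P_{\mathcal L}$ stabilize, so (R) follows from Proposition 4.2. Fix $n$ as in (R), and put $I_{\mathcal L}=P_{\mathcal L}^n$.

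In the situation of Proposition 3.2, we have $J^nL\subset\bigcap_jt^jL=0$. So $\mathcal J_x^n\hat M_x$ has zero generic module. By Proposition 4.2 this means:

> **(5.1)** If $Z$ is a component of $V(M)$ with generic leaf $\mathcal L$, then $Z\not\subset V(I_{\mathcal L}M)$.

**(1)** Suppose $V(M)\subset Y$. Let $\mathcal L$ be a leaf of maximal dimension in $Y$, and put $Y'=Y\setminus\mathcal L$ and $M'=I_{\mathcal L}M$.

By (R), $V(M'/I_{\mathcal L}M')$ misses $\mathcal L$. A component of $V(M')$ meeting $\mathcal L$ would have generic leaf $\mathcal L$ and would lie in $V(I_{\mathcal L}M')$. This contradicts (5.1), so $V(M')\subset Y'$.

Define $I_\emptyset=\mathcal A$ and $I_Y=I_{Y'}I_{\mathcal L}$. By induction, $I_YM=0$. The converse holds because $V(\mathcal A/I_Y)\subset Y$.

**(2)** We prove this for every $M\ne0$ whose nonzero submodules all have support $V(M)$. Let $Z$ be a component, with generic leaf $\mathcal L$. By (5.1), $I_{\mathcal L}M=0$. So $V(\mathcal A/\operatorname{Ann}M)$ is a closed union of leaves lying between $Z$ and $\overline{\mathcal L}$, and it equals $\overline{\mathcal L}$. In particular, $\mathcal L$ does not depend on $Z$.

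**(3)** Let $M$ be holonomic with $V(M)\subset Y$. We induct on the number of leaves of $Y$, with $\mathcal L$ and $Y'$ as in (1). Let $M_1\supset M_2\supset\cdots$ be submodules.

Suppose a component of the support of a subquotient of $M$ meets $\mathcal L$. By (3.1) it is Lagrangian there, so it is one of the finitely many components of $V(M)$. The multiplicities of the $M_j$ along these components stabilize. So for some $i$ and all $j\ge i$, we have $V(M_i/M_j)\subset Y'$.

By (1), each such $M_j$ contains $I_{Y'}M_i$. The module $M_i/I_{Y'}M_i$ is holonomic and supported on $Y'$, so it has finite length by induction. Hence the chain stabilizes. Since $M$ is also Noetherian, it has finite length. ∎

## 6. Proof of Theorem A

Let $Y$ be the union of the closures of the leaves meeting $V(M)$. Clearly $Y\subset V(\mathcal A/\operatorname{Ann}M)$. By (3.1), $2\dim V(M)\ge\dim Y$, with equality if $M$ is holonomic. It remains to prove
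$$V(\mathcal A/\operatorname{Ann}M)\subset Y.\tag{6.1}$$
In families (II) and (III), this follows from Theorem B(1). For the rest of this section, $\mathcal A$ is an arbitrary member of (I).

### An extension lemma

**Lemma 6.1.** *Let $Z\subset X$ be closed, irreducible and conical, and coisotropic in its generic leaf $\mathcal L$. Let $\tilde Z$ be its normalization, and let $Z^\circ\subset\tilde Z$ be the preimage of $\mathcal L$. Let $\Phi$ be a holomorphic function on $Z^\circ$ that is generically constant along the characteristic foliation. Then $\Phi$ extends to $\tilde Z$. If $\Phi$ is homogeneous of negative degree, then $\Phi=0$.*

*Proof.* Reflexive forms on klt varieties admit functorial pull-backs [Ke]. So the symplectic form $\omega$ pulls back to a regular form on every smooth variety mapping to $X$.

Its pull-back to a leaf is the symplectic form of that leaf. To see this, lift $H_f$ to a functorial resolution, where $\iota_{H_f}\omega=df$ still holds. Then restrict to a component of the preimage of the leaf that dominates it. The lifted field is tangent to this component, so the same identity holds on the leaf.

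By normality, it suffices to extend $\Phi$ across a general point of each divisor $D\subset\tilde Z\setminus Z^\circ$. At such a point, $\tilde Z$ and $D$ are smooth, and $D$ is immersed in a leaf of dimension $2m'\le2m-2$.

Put $z=\dim Z$. Since $Z$ is coisotropic, $\omega$ has generic rank $2(z-m)$ on $\tilde Z$. On the other hand, linear algebra in the smaller leaf gives
$$\operatorname{rank}\omega|_D\ \ge\ 2(z-1-m')\ \ge\ 2(z-m).$$
So $\omega$ has constant rank near our point, and $TD+\ker\omega=T\tilde Z$ there.

Hence there is a local holomorphic vector field in $\ker\omega$ transverse to $D$. It kills $\Phi$. In coordinates straightening this field, $\Phi$ does not depend on the coordinate transverse to $D$, so it extends.

Finally, $\tilde Z$ is a cone. A nonzero homogeneous function of negative degree would be unbounded near its vertex. ∎

### Reduction to a critical module

Call $M\neq0$ *critical* if all its proper quotients have support of smaller dimension. Every nonzero finitely generated module contains a critical submodule: minimize the dimension, and then the total multiplicity in that dimension. So every such module has a finite filtration with critical factors. The product of their annihilators, in the appropriate order, kills the module. We may therefore assume that $M$ is critical.

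Call the components of $V(M)$ of maximal dimension *top components*. Among their generic leaves, choose $\mathcal L$ of maximal dimension. A top component with a different generic leaf does not meet $\mathcal L$.

Put $P=P_{\mathcal L}$ and $\mathcal P=P_\hbar$. We show that a power of $P$ kills $M$, which proves (6.1). Suppose that no power does.

For a top component $Z'$, form the generic module of $M_\hbar$ at $Z'$, now with $\mathcal R=\mathcal A_\hbar$. Since $\mathcal A_\hbar/\mathcal P$ has no $\hbar$-torsion, $\{\mathcal A_\hbar,\mathcal P\}\subset\mathcal P$. The same holds after localization, so $\mathcal P$ defines an admissible bimodule. It is not nilpotent, because every nonzero submodule of $M$ has $Z'$ in its support.

Among the top components with generic leaf $\mathcal L$, choose $Z$ for which the slope $\alpha$ of $\mathcal P$ is smallest. Let $\mathfrak q$ be its ideal, so that $K=\mathbb C(Z)$. Let $\tilde{\mathfrak p}\subset\tilde{\mathfrak q}$ be the preimages of $\mathfrak p,\mathfrak q$ in $\mathcal A_\hbar$.

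### Step 1: a nonzero trace

Start with the lattice $L_1=\sum_i\hbar^{-i\alpha}\mathcal P^iL_0[t_1]$ at $Z$, where $t_1$ is a suitable root of $\hbar$. We have $\tilde{\mathfrak q}^rL_1\subset t_1L_1$. Put
$$t=t_1^{1/r},\qquad L=\sum_{i<r}t^{-i}\tilde{\mathfrak q}^iL_1[t].$$
Then $\tilde{\mathfrak q}L\subset tL$. Since $\mathcal P\tilde{\mathfrak q}=\tilde{\mathfrak q}\mathcal P$, the lattice $L$ is still stable under $\hbar^{-\alpha}\mathcal P$.

The action of $\hbar^{-\alpha}\mathcal P$ on the $K$-vector space $L/tL$ is not nilpotent. So for some $j\ge1$ the map
$$\tau:\mathcal P^j\to K,\qquad\tau(u)=\operatorname{tr}\big(\hbar^{-j\alpha}u\mid L/tL\big)$$
is nonzero. It is left $\mathcal A_\hbar$-linear. The construction is equivariant for the scaling action, so $\tau$ is homogeneous of degree $-j\alpha$.

### Step 2: the trace is flat along the characteristic foliation

Let $f\in\tilde{\mathfrak q}$. By (3.1), its Hamiltonian field restricts to a derivation $\xi$ of $K$. We claim that
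$$\tau(\{f,u\})=\xi(\tau(u)).\tag{6.2}$$

The operator $\theta=t^{-1}f$ acts on $L/\hbar^dL$. For $a\in\mathcal R_{\mathfrak q}$ we have $[\theta,a]=t^{-1}\hbar^d\{f,a\}$. Multiplication by $t^{-1}\hbar^d$ factors through $L/tL$. Hence $[\theta,\lambda]=t^{-1}\hbar^d\xi(\lambda)$ for $\lambda\in K$.

In a basis we can therefore write $\theta=\theta_0+t^{-1}\hbar^d\xi$, where $\theta_0$ is a matrix. Let $G$ be the matrix of $\hbar^{-j\alpha}u$. Then
$$t^{-1}\hbar^d\cdot\hbar^{-j\alpha}\{f,u\}=[\theta_0,G]+t^{-1}\hbar^d\,\xi(G).$$
Taking traces proves (6.2).

Now put
$$\mathcal V=\mathcal P^j\big/\big(\tilde{\mathfrak p}\mathcal P^j+\{\tilde{\mathfrak p},\mathcal P^j\}\big).$$
By the Leibniz and Jacobi identities, this is a finitely generated graded Poisson module over $\mathbb C[\overline{\mathcal L}]$. On $\mathcal L$ it is therefore a vector bundle with a flat connection, given by $\nabla_{H_a}=\{a,\cdot\}$.

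For $f\in\tilde{\mathfrak p}$ we have $\xi=0$. So by (6.2), $\tau$ factors through $\mathcal V$. Also by (6.2), $\tau$ sends flat sections to functions that are constant along the characteristic foliation of $Z$.

### Step 3: the trace has no poles over $\mathcal L$

Choose a lattice $L_{Z'}\supset L_0[t]$ at each top component $Z'$, as follows.

* At $Z$, take $L$.
* At the other top components with generic leaf $\mathcal L$, take $\sum_i\hbar^{-i\alpha}\mathcal P^iL_0[t]$. This is a lattice by the minimality of $\alpha$.
* At the remaining top components, take $L_0[t]$.

Let $\Lambda\subset M[t^{\pm1}]$ consist of the elements whose image lies in $L_{Z'}$ for every $Z'$.

We claim that $\Lambda$ is finitely generated. This is Gabber's maximality principle. Since $C$ is Gorenstein, $\mathcal A_\hbar[t]$ is Auslander–Gorenstein and Cohen–Macaulay; see [BjE, Le] for this and for purity. Since $M$ is critical, the nonzero finitely generated submodules of $M[t^{\pm1}]$ are pure of one grade $s$.

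For some $a$, the module $\hbar^a\Lambda$ lies in the union of the finitely generated $E\supset M_\hbar[t]$ for which $E/M_\hbar[t]$ vanishes at the generic points of all top components. Each such quotient has grade at least $s+2$. So all these $E$ embed compatibly in the finitely generated bidual
$$\operatorname{Ext}^s\big(\operatorname{Ext}^s(M_\hbar[t],\mathcal A_\hbar[t]),\mathcal A_\hbar[t]\big).$$
This proves the claim.

The image $\bar\Lambda$ of $\Lambda$ in $L/tL$ is thus a finitely generated $\mathbb C[Z]$-module. It spans $L/tL$ over $K$. Indeed, one can clear denominators, and then multiply by a high power of a function that vanishes on the other top components but not on $Z$.

Let $x\in Z\cap\mathcal L$. Choose $g\in C$ with $g(x)\ne0$ that vanishes on all top components whose generic leaf is not $\mathcal L$. For $u\in\mathcal P^j$ and large $e$, the operator $\tilde g^e\hbar^{-j\alpha}u$ preserves every $L_{Z'}$. So it preserves $\Lambda$ and $\bar\Lambda$. Its trace $g^e\tau(u)$ is therefore integral over $\mathbb C[Z]$.

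Hence $\tau(u)$ is regular on $Z^\circ$.

### Step 4: a flat section whose trace has negative degree

Take $x\in Z\cap\mathcal L$ smooth in $V(M)$. The completion of $\mathcal P^j$ is $\mathcal J_x^j$. It is generated by elements $\hbar^ib\in(J_\hbar)^j$, where $b\in J$. These commute with $\mathbb A$, so their classes are formal flat sections of $\mathcal V$. Since $\tau\ne0$, one such class $\sigma$ has $\tau(\sigma)\ne0$.

Consider the derivation of (2.1) given by the grading of $\mathcal B_\hbar$, together with $q_a\mapsto0$ and $p_a\mapsto d\,p_a$. By Proposition 2.2 it differs from $\mathsf{eu}$ by some $\{f,\cdot\}$, and $\{f,\cdot\}$ kills flat sections. So $\mathsf{eu}\,\sigma=i\sigma$. Thus $\tau(\sigma)$ is homogeneous of degree $i-j\alpha$.

This degree is negative. Indeed, $\tilde g$ is invertible in $\hat{\mathcal A}_x$, so $\hbar^{i-j\alpha}b$ preserves the completion $\hat\Lambda_x$. It acts on the quotient $\bar\Lambda\otimes\hat{\mathcal O}_{Z,x}$ with nonzero trace $\tau(\sigma)$. So its powers do not tend to zero on the lattice in $\hat N$ defined by $\hat\Lambda_x$. But the powers of $b\in J$ do tend to zero, by Proposition 3.2. Hence $i-j\alpha<0$.

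### Step 5: the contradiction

The normalization of $\overline{\mathcal L}$ is a conical symplectic singularity [Ka]. So the algebraic fundamental group of $\mathcal L$ is finite [Na]. Finitely generated linear groups are residually finite, so $\mathcal V$ has finite monodromy.

The formal flat section $\sigma$ converges. It has finitely many analytic continuations $\sigma_1,\dots,\sigma_l$, all of Euler weight $i$.

By Step 3, the elementary symmetric functions of $\tau(\sigma_1),\dots,\tau(\sigma_l)$ are single-valued holomorphic functions on $Z^\circ$. By Step 2, they are constant along the characteristic foliation. By Step 4, they are homogeneous of negative degree. Lemma 6.1 shows that they all vanish.

This contradicts $\tau(\sigma)\ne0$ and completes the proof of Theorem A. ∎

## 7. Proof of Theorem C

We may assume that $U$ is equidimensional. Write $H_f=H[f^{-1}]$.

**(1)** Let $M$ be a simple holonomic $H_f$-module. Put $m=\dim V(M)$ and $s=2\dim U-m$. Choose a nonzero finitely generated $H$-submodule $E\subset M$, so that $E[f^{-1}]=M$.

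The algebra $H$ is Auslander regular, and the grade of a module is the codimension of its support. So
$$E'=\operatorname{Ext}^s\big(\operatorname{Ext}^s(E,H),H\big)$$
has support of dimension at most $m$. Its localization is the bidual of the pure module $M$, and so contains $M$. Intersecting $M$ with the image of $E'$ gives a nonzero finitely generated $H$-submodule of $M$ with support of dimension at most $m$. Inside it, choose a nonzero submodule $N$ with minimal support.

By the proof of Theorem B(2), all components of $V(N)$ have the same generic leaf $\mathcal L$. Since $N[f^{-1}]=M$ is holonomic, (3.1) gives $\dim\mathcal L=2m$.

Every component of $V(N)$ is coisotropic in $\mathcal L$ and has dimension at most $m$. So it is the closure of a Lagrangian subvariety of $\mathcal L$. Its preimage in $T^*U$ is isotropic, and so are all subvarieties of that preimage [CG, Proposition 1.3.30]. Hence $N$ is holonomic.

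By Theorem B(3), $N$ has a simple submodule. This submodule localizes to $M$.

**(2)** This is Bernstein's argument, as in [BET]. By Theorem B(3), we may assume that $M$ is simple. Fix $0\ne u\in M$.

Let $\lambda$ be a variable. The field $\Bbbk=\overline{\mathbb C(\lambda)}$ is abstractly isomorphic to $\mathbb C$, so the preceding results apply over it. Twisting $\Bbbk\otimes M$ by conjugation with $f^\lambda$ gives a simple holonomic module $Mf^\lambda$ over $\Bbbk\otimes H_f$.

By (1), $H_\Bbbk\, uf^{\lambda+n}$ is holonomic for large $n$. Shifting $\lambda$ shows that $H_\Bbbk\, uf^\lambda$ is holonomic. It has finite length, so the descending chain $H_\Bbbk\, uf^{\lambda+n}$ stabilizes. Shifting again and clearing denominators gives
$$b(\lambda)\,uf^\lambda=D(\lambda)\,uf^{\lambda+1},\qquad 0\ne b\in\mathbb C[\lambda],\quad D\in H[\lambda].$$
It follows that $M=Hf^{-n}u$ for all large $n$.

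Finally, finitely many elements of $H[\lambda]$ kill $uf^\lambda$ and have symbols in $C[\lambda]$ that cut out an isotropic subvariety over $\Bbbk$. For all but finitely many values of $\lambda$, their specializations also cut out an isotropic subvariety. Specializing at $\lambda=-n$, with $n$ large, shows that $M=Hf^{-n}u$ is holonomic over $H$. ∎
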